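\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\FL}[1]{\mathrm{F}L^{#1}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
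\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Dynamical propagation and critical exponents]{Dynamical propagation and critical exponents of Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every real number $p>2$, we construct a finitely generated group that has the fixed point property for affine isometric actions on $L^q$-spaces precisely when $q<p$. Hence every number in $(2,\infty)$ is the critical exponent of a Kazhdan group. It also follows that the properties $\FL{p}$, $p\geq 2$, are pairwise distinct, already among hyperbolic groups. Our groups are built from isometries of finite dynamical propagation. By the same method, we show that for no $1\leq p<2$ does property (T) imply the fixed point property for non-commutative $L^p$-spaces.
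\end{abstract}

\maketitle

\section{INTRODUCTION}\label{sec:intro}

A group has \emph{property $\FL{p}$} if all its affine isometric actions on $L^p$-spaces have a fixed point. For countable groups, $\FL{2}$ is Kazhdan's property (T). A Kazhdan group has $\FL{p}$ for all $1\leq p<2+\varepsilon$, where $\varepsilon>0$ depends on the group \cite{BFGM,BGM}. For large $p$, the behaviour varies: lattices in simple groups of higher rank have $\FL{p}$ for every $p$ \cite{BFGM}, whereas infinite hyperbolic groups eventually lose it \cite{BP,Yu}. Chatterji, Dru\c{t}u and Haglund \cite{CDH} asked how $\FL{p}$ depends on $p$. Marrakchi and de la Salle \cite{MdlS} proved that the dependence is monotone, so that every Kazhdan group $G$ has a \emph{critical exponent} $p(G)\in(2,\infty]$ with
\[
 \{q\in[1,\infty)\mid G\text{ has }\FL{q}\}=[1,p(G)).
\]

This leaves the problem of which numbers are critical exponents, and in particular whether the properties $\FL{p}$, $p\geq 2$, are all different. Lower bounds on $p(G)$ come from spectral criteria \cite{NS,Bou,Now,DM,dLdlS}, and upper bounds from $\ell^p$-cohomology and conformal dimension \cite{BP}. Together they show that $p(G)$ takes arbitrarily large finite values, but the bounds do not match. To our knowledge, no finite critical exponent has been computed, and it has not been ruled out that the above $\varepsilon$ can be chosen independently of the group. Our first result solves this problem.

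\begin{thmA}\label{thmA:exponent}
For every $2<p<\infty$, there is a finitely generated group $G_p$ with the following properties:
\begin{enumerate}
 \item $G_p$ acts on $L^p[0,1]$ by affine isometries with unbounded orbits;
 \item every affine isometric action of $G_p$ on a uniformly convex Banach space of cotype $q<p$ has a fixed point.
\end{enumerate}
In particular, $G_p$ has property {\rm (T)} and its critical exponent is exactly $p$.
\end{thmA}

Only countably many numbers can be critical exponents of finitely presented groups. Combined with standard tools, Theorem~\ref{thmA:exponent} shows that these numbers are dense in $[2,\infty)$.

\begin{corA}\label{corA:hyperbolic}
For all $2\leq q<p<\infty$, there is a hyperbolic group that has $\FL{q}$ but not $\FL{p}$.
\end{corA}

It also shows that fixed point properties of discrete groups detect the cotype of a Banach space $Y$. Write $q_Y$ for the infimum of the cotypes of $Y$.

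\begin{corA}\label{corA:cotype}
Let $Y$ be an infinite-dimensional uniformly convex Banach space and $2<p<\infty$. The following are equivalent:
\begin{enumerate}
 \item $q_Y<p$;
 \item every affine isometric action of $G_p$ on a Banach space that is finitely representable in $Y$ has a fixed point.
\end{enumerate}
\end{corA}

Our second topic is the range $p<2$. There, property (T) implies $\FL{p}$ because $\norm{x-y}_p^p$ is a kernel of conditionally negative type. This argument is not available for the non-commutative $L^p$-spaces of von Neumann algebras. Olivier \cite{Oli} showed that property (T) still gives a spectral gap for linear isometric representations on these spaces, and fixed point theorems are known for particular groups and particular linear parts \cite{Mim13,MdlS}. As far as we know, it has been open whether the implication itself extends to the non-commutative setting. We show that it does not.

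\begin{thmA}\label{thmA:noncommutative}
For every $1\leq p<2$, there is a finitely generated group with property {\rm (T)} that acts by affine isometries with unbounded orbits on $L^p(\mathcal M)$. Here $\mathcal M$ is the tensor product of $L^\infty[0,1]$ and the hyperfinite ${\rm II}_\infty$ factor.
\end{thmA}

Since non-commutative $L^2$-spaces are Hilbert spaces, it follows that the monotonicity theorem of Marrakchi and de la Salle fails for non-commutative $L^p$-spaces.

The operators in our construction resemble those studied by de Laat, Vigolo and Winkel \cite{dLVW}. They replace a non-singular action by the collection of all its operators of \emph{finite dynamical propagation}. They show that this collection only depends on the measure class, and that it consists of the finite sums of multiplication operators times Koopman operators. We use the isometries of $L^p(\RR)$ of this form, for a countable group of affine maps of $\RR$. They form a countable group that cannot distinguish between two step functions of the same $L^p$-norm, and the Radon--Nikodym derivatives make this true for the exponent $p$ only. We then implement all these isometries by elements of a single lattice of higher rank. For Theorem~\ref{thmA:noncommutative}, the values of the step functions are themselves operators of finite dynamical propagation.

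To treat both cases at once, fix $1\leq p<\infty$. Fix also a countable real closed field $\KK\subseteq\RR$ that contains $r^p$ and $r^{1/p}$ for all its positive elements $r$. Such a field is obtained from $\QQ$ by alternately adjoining these powers and taking the algebraic closure in $\RR$.

\begin{de}\label{de:admissible}
Let $E$ be a separable Banach space, $\Delta$ a countable group of linear isometries of $E$ containing $-\id$, and $\eta\in E$ a unit vector. Set
\[
 \CC\coloneqq\{r\delta\eta\mid r\in\KK,\ \delta\in\Delta\}.
\]
The triple $(E,\Delta,\eta)$ is \emph{admissible} if $\CC+\CC$ is closed under addition. In that case, $\CS\subseteq L^p(\RR;E)$ denotes the additive group generated by the functions $\one_{[a,b)}v$ with $a,b\in\KK$ and $v\in\CC$. A function in $\CS$ is \emph{pure} if all its values lie in $\CC$.
\end{de}

\begin{thmA}\label{thmA:general}
For every admissible triple $(E,\Delta,\eta)$, there is a finitely generated group $G$ containing $\CS$ with the following properties:
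\begin{enumerate}
 \item $G$ acts on $L^p([0,1];E)$ by affine isometries with unbounded orbits;
 \item if $G$ acts by affine isometries on a uniformly convex Banach space $Y$ without fixed point, then there are $o\in Y$, $C>0$ and a non-decreasing unbounded function $\omega\colon[0,\infty)\to[0,\infty)$ such that
 \[
  \omega(\norm{f})\leq\norm{f\cdot o-o}_Y\leq C(1+\norm{f})\qquad\text{for all pure }f\in\CS.
 \]
\end{enumerate}
\end{thmA}

Thus a fixed-point-free action of $G$ yields a coarse embedding of sorts, and obstructions to such embeddings become fixed point theorems.

\begin{rmk}
The proofs rely on two deep results: strong Banach property (T), due to Lafforgue \cite{Laf} and de la Salle \cite{dlS}, and the theorem of Mendel and Naor \cite{MN} on coarse embeddings and cotype. Several further ingredients are adapted from known ideas. Lemma~\ref{lem:transitive} is a countable form of the classical almost transitivity of $L^p$ (see \cite{Rol}). Lemma~\ref{lem:ping-pong} is a ping-pong argument in the style of \cite{BCH}. Proposition~\ref{prop:extension} uses the enveloping action of a partial action \cite{Aba}. The nearest point argument in Section~\ref{ssec:fixed point} is in the spirit of \cite{Sha06,Mim15}. Finally, Lemma~\ref{lem:poincare} is a metric form of the classical obstruction to embedding Schatten classes into commutative spaces \cite{Pis,Kal}.
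\end{rmk}

\begin{rmk}
Our groups are semidirect products of a countable abelian group with $\SL_3(\FF_2[t])$. We do not determine the exact critical exponent of the hyperbolic groups in Corollary~\ref{corA:hyperbolic}, and the method gives no information on lattices in $\mathrm{Sp}(n,1)$.
\end{rmk}

\subsection*{Structure of the paper}
Section~\ref{sec:prelims} collects the results that we quote. In Section~\ref{sec:isometries} we introduce the relevant isometries of finite dynamical propagation, and in Section~\ref{sec:general} we prove Theorem~\ref{thmA:general}. Theorem~\ref{thmA:exponent} and its corollaries are deduced in Section~\ref{sec:exponents}, and Theorem~\ref{thmA:noncommutative} in Section~\ref{sec:noncommutative}.

\section{PRELIMINARIES: BANACH SPACES AND ACTIONS}\label{sec:prelims}

\subsection{Banach spaces}
Banach spaces are real, and complex spaces are regarded as real ones. We use three standard facts about a uniformly convex Banach space $Y$. It has non-trivial type and finite cotype. Every non-empty closed convex subset of $Y$ contains a unique point nearest to a given point. Every group of isometries of $Y$ with a bounded orbit has a fixed point, namely the circumcentre of that orbit.

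For $1<q<\infty$, every $L^q$-space is uniformly convex and has cotype $\max\{q,2\}$. If it is infinite-dimensional, it has no smaller cotype.

A map $\phi\colon Z\to Y$ between Banach spaces is a \emph{coarse embedding} if there are non-decreasing unbounded functions $\omega_\pm\colon[0,\infty)\to[0,\infty)$ such that $\omega_-(\norm{z-z'})\leq\norm{\phi(z)-\phi(z')}\leq\omega_+(\norm{z-z'})$ for all $z,z'\in Z$.

\begin{thm}[Mendel--Naor \cite{MN}]\label{thm:MN}
If a Banach space $Z$ coarsely embeds into a Banach space $Y$ of non-trivial type, then $q_Z\leq q_Y$.
\end{thm}

\subsection{Fixed point properties}
Throughout, we set
\[
 \Lambda\coloneqq\SL_3(\FF_2[t]).
\]
This is a lattice in $\SL_3(\FF_2(\!(t^{-1})\!))$. It is generated by the elementary matrices whose off-diagonal entry is $1$ or $t$.

\begin{thm}[Lafforgue \cite{Laf}, de la Salle \cite{dlS}]\label{thm:strong T}
Every affine isometric action of $\Lambda$ on a Banach space $Y$ of non-trivial type has a fixed point.
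\end{thm}

This is the usual consequence of \cite[Theorem 1.4]{dlS}. The affine action extends from $Y\times\{1\}$ to a linear representation on $Y\oplus\RR$ whose norm grows at most linearly in the word length. The cited theorem then provides convex combinations of the orbit of $(0,1)$ that converge to an invariant vector.

\begin{thm}[Marrakchi--de la Salle \cite{MdlS}]\label{thm:MdlS}
Let $1\leq p\leq q<\infty$. If a countable group has an affine isometric action with unbounded orbits on an $L^p$-space, then it has one on an $L^q$-space.
\end{thm}

\subsection{Dynamical propagation}
Let $\Gamma\curvearrowright(X,\mu)$ be a non-singular action of a countable group on a standard measure space. An operator on $L^2X$ has \emph{finite dynamical propagation} if there is a finite set $Q\subseteq\Gamma$ such that it maps $L^2A$ into $L^2(Q\cdot A)$ for all measurable $A\subseteq X$.

\begin{thm}[de Laat--Vigolo--Winkel {\cite[Theorem A]{dLVW}}]\label{thm:dLVW}
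The operators of finite dynamical propagation are the finite sums $\sum_\gamma f_\gamma\lambda_\gamma$, where $f_\gamma\in L^\infty X$ and $\lambda$ is the Koopman representation. If the action is essentially free, this identifies the $*$-algebra of these operators with $L^\infty X\rtimes_{\rm alg}\Gamma$.
\end{thm}

\section{ISOMETRIES OF FINITE DYNAMICAL PROPAGATION}\label{sec:isometries}

In this section and the next, we fix $p$, $\KK$ and an admissible triple $(E,\Delta,\eta)$. An \emph{interval} always means a set $[a,b)$ with $a<b$ in $\KK$. For an interval $I$, let $\CS_I\leq\CS$ be the subgroup of functions vanishing outside $I$. We set
\[
 \xi\coloneqq\one_{[0,1)}\eta\in\CS.
\]

\begin{de}
Let $W$ be the set of pairs $w=(\gamma,\delta)$, where $\gamma\colon\RR\to\RR$ is a bijection and $\delta\colon\RR\to\Delta$ is a map, for which there are finitely many disjoint intervals such that:
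\begin{itemize}
 \item on each of them, $\delta$ is constant and $\gamma$ is an increasing affine map with coefficients in $\KK$;
 \item outside their union, $\gamma(x)=x$ and $\delta(x)=\id$.
\end{itemize}
We write $w\cdot x\coloneqq\gamma(x)$. The \emph{weight} of $w$ at $x$ is
\[
 c(w,x)\coloneqq\gamma'(x)^{-1/p}\,\delta(x)\in\mathrm{GL}(E),
\]
where $\gamma'$ denotes the right derivative.
\end{de}

The set $W$ is a countable group, with product determined by
\[
 (w_1w_2)\cdot x=w_1\cdot(w_2\cdot x),\qquad c(w_1w_2,x)=c(w_1,w_2\cdot x)\,c(w_2,x).
\]
It acts on $L^p(\RR;E)$ by linear isometries via
\[
 (wf)(w\cdot x)\coloneqq c(w,x)f(x).
\]
Each of these isometries is a finite sum of multiplication operators times $L^p$-Koopman operators of the non-singular action $\KK\rtimes\KK_{>0}\curvearrowright\RR$, as in Theorem~\ref{thm:dLVW}. By the choice of $\KK$, the group $W$ preserves $\CS$ and the set of pure functions.

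Any two non-empty finite unions of intervals are related by a piecewise affine bijection as above. Applying this to complements inside a large interval, we see that every piecewise affine bijection between two such unions, with any piecewise constant $\delta$, extends to an element of $W$.

\begin{lem}\label{lem:transitive}\leavevmode
\begin{enumerate}[\rm(i)]
 \item Pure functions of the same norm lie in the same $W$-orbit.
 \item If $f_1,f_2$ are pure and $\norm{f_1}\leq\norm{f_2}$, then $f_1\in Wf_2+Wf_2$.
 \item Every element of $\CS$ is a sum of two pure functions, and $W\xi$ generates $\CS$.
 \item For any two intervals $I$ and $J$, there is $w\in W$ with $w\CS_I=\CS_J$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Since $-\id\in\Delta$, a non-zero pure function has the form $f=\sum_i\one_{I_i}r_i\delta_i\eta$ with disjoint intervals $I_i$, numbers $r_i\in\KK_{>0}$ and $\delta_i\in\Delta$. Let $r\coloneqq\norm{f}^p=\sum_ir_i^p\abs{I_i}$, which lies in $\KK$. Map the intervals $I_i$, with slopes $r_i^p$, onto consecutive intervals filling $[0,r)$, and put $\delta=\delta_i^{-1}$ on $I_i$. Any extension $w\in W$ satisfies $wf=\one_{[0,r)}\eta$.

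(ii) Let $r\coloneqq\norm{f_2}^p$ and $r'\coloneqq2^{-p}\norm{f_1}^p$. Both lie in $\KK$, and $r'\leq r$. The two functions $(\one_{[0,r')}\pm\one_{[r',r)})\eta$ are pure of norm $\norm{f_2}$. Their sum is pure of norm $\norm{f_1}$. Now apply (i).

(iii) By admissibility, every element of $\CS$ takes its values in $\CC+\CC$, which gives the first claim. The second follows from (ii) with $f_2=n\xi$ for a large integer $n$.

(iv) Take any $w$ that maps $I$ affinely onto $J$.
\end{proof}

\begin{rmk}
It is essential that $W$ only preserves the measure class. If it preserved the measure, then $\CS\rtimes W$ would act with unbounded orbits on $L^q(\RR;E)$ for every $q$.
\end{rmk}

\section{PROOF OF THEOREM~\ref{thmA:general}}\label{sec:general}

We would like to implement $W$ by elements of $\Lambda$, as these have a common fixed point in every uniformly convex space. One could map a free subgroup of $\Lambda$ onto $W$ and induce. However, the resulting group would act with unbounded orbits on a Hilbert space, by counting on how many copies of $\RR$ a function is supported. We therefore glue these copies to one another along the generators of $\Lambda$.

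Fix a finite generating set $S$ of $\Lambda$ containing the identity $e$, and put
\[
 B\coloneqq\{s_1s_2^{-1}\mid s_1,s_2\in S,\ s_1\neq s_2\}.
\]
This is a finite symmetric subset of $\Lambda\smallsetminus\{e\}$.

\subsection{A free subgroup in general position}

\begin{lem}\label{lem:ping-pong}
There is a free subgroup $F\leq\Lambda$ of countably infinite rank such that every non-empty product whose factors lie alternately in $F\smallsetminus\{e\}$ and in $B$ is different from $e$.
\end{lem}
\begin{proof}
Call a triple $(i,a,j)$ with $i,j\in\{1,2,3\}$ and $a\in B\cup\{e\}$ \emph{reduced} unless $a=e$ and $i=j$. We first choose $v_i,v_i'\in\FF_2[t]^3$, for $i=1,2,3$, such that the linear forms $\ell_i\coloneqq\det(v_i,v_i',\,\cdot\,)$ satisfy
\begin{equation}\label{eq:general position}
 \ell_i(av_j)\neq0\qquad\text{for all reduced triples }(i,a,j).
\end{equation}
Each of these finitely many expressions is a non-zero polynomial in the coordinates of the six vectors. For $i\neq j$ this is clear. For $i=j$, the matrix $a$ is not scalar, because $e$ is the only scalar matrix in $\Lambda$. Hence some vector $v$ is linearly independent from $av$, and $\det(v,v',av)\neq0$ for a suitable $v'$. As $\FF_2[t]$ is an infinite domain, \eqref{eq:general position} can be achieved.

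Equip $\FF_2[t]$ with the ultrametric absolute value $\abs{z}=2^{\deg z}$, so that non-zero elements have absolute value at least $1$. The norm of a vector, linear form or matrix is the largest absolute value of an entry. Let $C\geq1$ bound $\norm{a}$, $\norm{v_i}$ and $\norm{\ell_i\circ a}$ for all $i$ and all $a\in B\cup\{e\}$. Choose $T\in\FF_2[t]$ with $\abs{T}>C^3$, and define
\[
 u_i(y)\coloneqq y+T\ell_i(y)v_i.
\]
Since $\ell_i(v_i)=0$ and the characteristic is $2$, each $u_i$ is an involution in $\Lambda$.

Say that a vector $y$ has \emph{type} $(j,z)$, where $z\in\FF_2[t]$, if $\norm{y-zv_j}<\abs{z}/C$. In that case $\abs{z}\leq\norm{y}\leq C\abs{z}$. If moreover $(i,a,j)$ is reduced, then \eqref{eq:general position} and the ultrametric inequality give $\abs{\ell_i(ay)}\geq\abs{z}$. Setting $z'\coloneqq T\ell_i(ay)$, we obtain
\[
 \norm{u_iay-z'v_i}=\norm{ay}\leq C^2\abs{z}<\abs{z'}/C.
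\]
So $u_iay$ has type $(i,z')$, with $\abs{z'}\geq\abs{z}$.

Now consider a product
\[
 g=u_{i_1}a_1u_{i_2}\cdots a_{n-1}u_{i_n},\qquad n\geq1,
\]
in which all triples $(i_k,a_k,i_{k+1})$ are reduced. Let $y$ be a standard basis vector with $\ell_{i_n}(y)\neq0$. Then $u_{i_n}y$ has type $(i_n,z)$ with $\abs{z}\geq\abs{T}$. By induction, $\norm{gy}\geq\abs{T}>C^2$. It follows that $a_0ga_n\neq e$ for all $a_0,a_n\in B\cup\{e\}$, because $\norm{a_0^{-1}a_n^{-1}}\leq C^2$.

In particular, $u_1,u_2,u_3$ generate a free product of three groups of order $2$. Let $F$ be a free subgroup of it of countably infinite rank. An alternating product as in the statement is either a single element of $B$, or it expands to a product $a_0ga_n$ as above.
\end{proof}

\subsection{Extending the isometries to the lattice}
Fix $F$ as in Lemma~\ref{lem:ping-pong} and a surjective homomorphism $\rho\colon F\to W$. Choose a bijection $s\mapsto j_s$ from $S$ to $\{0,\dots,\abs{S}-1\}$ with $j_e=0$, and let
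\[
 I_s\coloneqq[j_s,j_s+1).
\]

\begin{prop}\label{prop:extension}
There are a Banach space $V$ isometric to $L^p([0,1];E)$, a linear isometric representation $\pi$ of $\Lambda$ on $V$, and a linear isometric embedding $\iota\colon L^p(\RR;E)\to V$ such that:
\begin{enumerate}[\rm(i)]
 \item $\pi(g)\iota(f)=\iota(\rho(g)f)$ for all $g\in F$ and all $f$;
 \item $\pi(s)\iota(f)=\iota(f(\,\cdot\,-j_s))$ for all $s\in S$ and all $f$ vanishing outside $I_e$.
\end{enumerate}
\end{prop}
\begin{proof}
We consider two kinds of \emph{moves} on $\RR$. Each has a label in $\Lambda$ and, at every point where it is defined, a weight in $\mathrm{GL}(E)$.
\begin{itemize}
 \item For $g\in F$, the move $x\mapsto\rho(g)\cdot x$ is defined everywhere. It has label $g$ and weight $c(\rho(g),x)$.
 \item For $s_1,s_2\in S$, the translation from $I_{s_2}$ onto $I_{s_1}$ is defined on $I_{s_2}$. It has label $s_1s_2^{-1}$ and weight $\id$.
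\end{itemize}
A \emph{path} starting at $x$ is a finite sequence of moves that can be applied successively to $x$. Its label and its weight are the products of those of its moves, with later moves on the left. Paths can be concatenated and reversed.

We claim that a path with label $e$ ends at its starting point and has weight $\id$. Two consecutive moves of the first kind can be merged into one, because $\rho$ is a homomorphism. Two consecutive moves of the second kind can be merged as well: the intervals $I_s$ are disjoint, so the second move starts in the interval in which the first one ends. A move with label $e$ is an identity map of weight $\id$ and can be deleted. These operations do not change the endpoint, the label or the weight. When none of them applies any more, the labels of the moves lie alternately in $F\smallsetminus\{e\}$ and in $B$. By Lemma~\ref{lem:ping-pong} the path is then empty, which proves the claim.

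For $g\in\Lambda$, let $D_g$ be the set of points $x$ at which some path with label $g$ starts. By the claim, the endpoint $\alpha_g(x)$ and the weight $c_g(x)$ do not depend on the choice of this path. We have $D_e=\RR$, $\alpha_e=\id$ and $\alpha_{g^{-1}}=\alpha_g^{-1}$. If $x\in D_g$ and $\alpha_g(x)\in D_h$, then $x\in D_{hg}$ and
\begin{equation}\label{eq:partial action}
 \alpha_{hg}(x)=\alpha_h(\alpha_g(x)),\qquad c_{hg}(x)=c_h(\alpha_g(x))\,c_g(x).
\end{equation}
There are only countably many sequences of moves. Hence $D_g$ splits into countably many Borel sets, on each of which $\alpha_g$ is affine of some slope $\kappa>0$ and $c_g$ is a constant in $\kappa^{-1/p}\Delta$. In particular, for every Borel set $P\subseteq D_g$ and every measurable $f\colon P\to E$,
\begin{equation}\label{eq:change of variables}
 \int_{\alpha_g(P)}\norm{(c_gf)(\alpha_g^{-1}(y))}^p\,dy=\int_P\norm{f(x)}^p\,dx.
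\end{equation}

By \eqref{eq:partial action}, declaring
\[
 (h,x)\sim(hg^{-1},\alpha_g(x))\qquad(g,h\in\Lambda,\ x\in D_g)
\]
defines an equivalence relation on $\Lambda\times\RR$. Every class meets every sheet $\{h\}\times\RR$ at most once. Enumerate $\Lambda$ starting with $e$, and select from each class the point that lies on the earliest sheet. The selected points form a Borel transversal $X$ containing $\{e\}\times\RR$. We equip each sheet with the Lebesgue measure.

Let $V$ be the space of measurable functions $\Phi\colon\Lambda\times\RR\to E$, up to null sets, such that
\[
 \Phi(hg^{-1},\alpha_g(x))=c_g(x)\Phi(h,x)\qquad(g,h\in\Lambda,\ x\in D_g)
\]
and $\norm{\Phi}^p\coloneqq\int_X\norm{\Phi(h,x)}^p<\infty$. By \eqref{eq:partial action}, restriction to $X$ identifies $V$ with $L^p(X;E)$. As $X$ is standard, $\sigma$-finite and non-atomic, this space is isometric to $L^p([0,1];E)$.

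Any other Borel transversal is obtained by cutting $X$ into countably many Borel pieces and moving each of them by a map $(h,x)\mapsto(hg^{-1},\alpha_g(x))$. By \eqref{eq:change of variables}, it defines the same norm on $V$. Left translations in the first coordinate send transversals to transversals. Therefore
\[
 (\pi(g)\Phi)(h,x)\coloneqq\Phi(g^{-1}h,x)
\]
is an isometric representation of $\Lambda$ on $V$.

Let $\iota(f)$ be the element of $V$ that equals $f$ on $\{e\}\times\RR$ and vanishes on the rest of $X$. Suppose that $f$ vanishes outside $D_g$. Then $\pi(g)\iota(f)$ vanishes outside the classes of the points $(g,x)\sim(e,\alpha_g(x))$ with $x\in D_g$, and
\[
 (\pi(g)\iota(f))(e,\alpha_g(x))=c_g(x)\,(\pi(g)\iota(f))(g,x)=c_g(x)f(x).
\]
Applying this to paths consisting of a single move gives (i) and (ii).
\end{proof}

From now on, we identify $L^p(\RR;E)$ with its image under $\iota$. Let $M\leq V$ be the additive subgroup generated by $\pi(\Lambda)\xi$, and define
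\[
 G\coloneqq M\rtimes_\pi\Lambda.
\]
This group is generated by $S$ and $\xi$. By Proposition~\ref{prop:extension}(i) and Lemma~\ref{lem:transitive}(iii), we have $\CS\leq M$, and every element of $W$ acts on $\CS$ as conjugation by an element of $\Lambda$.

\subsection{Finding a fixed point}\label{ssec:fixed point}
The group $M$ is much larger than $\CS$, and we have no description of it. The following lemma shows that none is needed.

\begin{lem}\label{lem:nearest point}
Let $G$ act by affine isometries on a uniformly convex Banach space $Y$. If $\CS$ has a bounded orbit, then $G$ has a fixed point.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:strong T}, $\Lambda$ fixes a point $o\in Y$. By assumption, $\CS$ has a fixed point too. Hence, for every interval $I$, the set $\Fix(\CS_I)$ is non-empty, closed and convex. Let $z_I$ be its point nearest to $o$.

If $g\in\Lambda$ satisfies $g\CS_Ig^{-1}=\CS_J$, then $g$ fixes $o$ and maps $\Fix(\CS_I)$ onto $\Fix(\CS_J)$. Therefore
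\begin{equation}\label{eq:nearest}
 g\cdot z_I=z_J.
\end{equation}
By Lemma~\ref{lem:transitive}(iv), such a $g$ exists for all $I$ and $J$. It follows that $\norm{z_I-o}$ does not depend on $I$.

Now suppose that $I\subseteq J$. Then $z_J$ belongs to $\Fix(\CS_I)$ and is as close to $o$ as $z_I$ is, so $z_J=z_I$. Any two intervals are contained in a third one. Hence all the points $z_I$ are equal to a single point $z$, and this point is fixed by $\xi$.

For $s\in S$, Proposition~\ref{prop:extension}(ii) gives $s\CS_{I_e}s^{-1}=\CS_{I_s}$. By \eqref{eq:nearest}, we have $s\cdot z=z$. Thus $z$ is fixed by a generating set of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA:general}]
Let $M$ act on $V$ by translations and let $\Lambda$ act by $\pi$. This is an affine isometric action of $G$ with unbounded orbits, which proves (1).

For (2), let $G$ act on $Y$ without fixed point. Let $o$ be a point fixed by $\Lambda$, and set $\psi(f)\coloneqq\norm{f\cdot o-o}$ for $f\in\CS$. The function $\psi$ is subadditive. It is also $W$-invariant, because $W$ is implemented by elements that fix $o$. Lemma~\ref{lem:transitive}(ii) therefore gives
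\begin{equation}\label{eq:monotone}
 \psi(f_1)\leq2\psi(f_2)\qquad\text{for pure }f_1,f_2\text{ with }\norm{f_1}\leq\norm{f_2}.
\end{equation}
Taking $f_2=\lceil\norm{f}\rceil\xi$, we obtain $\psi(f)\leq2\psi(\xi)(1+\norm{f})$ for every pure $f$. In particular,
\[
 \omega(r)\coloneqq\tfrac12\sup\{\psi(f)\mid f\text{ pure},\ \norm{f}\leq r\}
\]
is finite. It is non-decreasing, and \eqref{eq:monotone} shows that $\omega(\norm{f})\leq\psi(f)$ for pure $f$.

If $\omega$ were bounded, then $\psi$ would be bounded on $\CS$ by Lemma~\ref{lem:transitive}(iii). By Lemma~\ref{lem:nearest point}, $G$ would then have a fixed point. Hence $\omega$ is unbounded.
\end{proof}

\section{CRITICAL EXPONENTS}\label{sec:exponents}

\begin{proof}[Proof of Theorem~\ref{thmA:exponent}]
The triple $(\RR,\{\pm\id\},1)$ is admissible, with $\CC=\KK$. In this case every element of $\CS$ is pure, and $\CS$ is dense in $L^p(\RR)$. Let $G_p$ be the group given by Theorem~\ref{thmA:general}. It satisfies (1).

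Suppose that $G_p$ acts without fixed point on a uniformly convex space $Y$, and let $o$, $C$ and $\omega$ be as in Theorem~\ref{thmA:general}. For all $f_1,f_2\in\CS$ we then have
\[
 \omega(\norm{f_1-f_2})\leq\norm{f_1\cdot o-f_2\cdot o}\leq C(1+\norm{f_1-f_2}).
\]
Precomposing $f\mapsto f\cdot o$ with a map $L^p(\RR)\to\CS$ that moves every point by at most $1$, we obtain a coarse embedding of $L^p(\RR)$ into $Y$. By Theorem~\ref{thm:MN}, $q_Y\geq p$. This proves (2).

By (2), the group $G_p$ has $\FL{q}$ for $1<q<p$. In particular it has property (T), and hence $\FL{1}$ \cite{BGM}. By (1) and Theorem~\ref{thm:MdlS}, it fails $\FL{q}$ for every $q\geq p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA:hyperbolic}]
We use three known results.
\begin{enumerate}[(a)]
 \item Property $\FL{q}$ is open in the space of marked groups. Hence a finitely generated group with $\FL{q}$ is a quotient of a finitely presented group with $\FL{q}$. This goes back to Shalom and Gromov; see \cite{Sta}.
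 \item There is a non-elementary hyperbolic group $H$ with $\FL{q}$ \cite{NS,Bou,DM}.
 \item For every non-elementary hyperbolic group $H$ and every finitely presented group $Q$, there is an exact sequence $1\to N\to\Gamma\to Q\to1$ in which $\Gamma$ is hyperbolic and $N$ is a quotient of $H$ \cite{BO}.
\end{enumerate}
By (a), there is a finitely presented group $Q$ with $\FL{q}$ that surjects onto $G_p$. Let $H$ be as in (b), and let $\Gamma$ be as in (c). Since $\Gamma$ surjects onto $G_p$, it does not have $\FL{p}$.

Let $\Gamma$ act by affine isometries on an $L^q$-space. The set $\Fix(N)$ is non-empty, so it is a translate of the space of $N$-invariant vectors of the linear part. That space is the range of a contractive projection \cite[Proposition 2.6]{BFGM}, and is therefore isometric to an $L^q$-space \cite{Tza}. Hence $Q$ has a fixed point in $\Fix(N)$, and $\Gamma$ has $\FL{q}$.
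\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA:cotype}]
Uniform convexity and cotype pass to finitely representable spaces, so (1) implies (2) by Theorem~\ref{thmA:exponent}. Conversely, suppose that $q_Y\geq p$. By the Maurey--Pisier theorem \cite{MP}, $\ell^{q_Y}$ is finitely representable in $Y$, and hence so is every $L^{q_Y}$-space. Since $G_p$ does not have $\FL{q_Y}$, condition (2) fails.
\end{proof}

\section{NON-COMMUTATIVE $L^p$-SPACES}\label{sec:noncommutative}

In this section, $1\leq p<2$. Consider the free action $\QQ\curvearrowright\RR$ by translations, with Koopman representation $\lambda$. By Theorem~\ref{thm:dLVW}, we may regard its operators of finite dynamical propagation as a $*$-subalgebra of the von Neumann crossed product $\CN\coloneqq L^\infty(\RR)\rtimes\QQ$. This is the hyperfinite ${\rm II}_\infty$ factor, with trace $\tau(\sum_af_a\lambda_a)=\int f_0$. Let $E\coloneqq L^p(\CN)$, with norm $\tau(\abs{x}^p)^{1/p}$. Note that
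\[
 L^p([0,1];E)=L^p(\mathcal M),\qquad\text{where }\mathcal M=L^\infty[0,1]\mathbin{\overline{\otimes}}\CN.
\]

For $m\geq1$ and $i,j\in\ZZ$, the operators
\[
 e^m_{ij}\coloneqq\one_{[i/m,(i+1)/m)}\lambda_{(i-j)/m}
\]
are matrix units with $\tau(e^m_{ii})=1/m$. Let $\CA_m$ be the $\KK$-span of those with $-m^2\leq i,j<m^2$. It is a matrix algebra over $\KK$ with unit $P_m\coloneqq\one_{[-m,m)}$. We have $\CA_m\subseteq\CA_{m'}$ whenever $m$ divides $m'$, so $\CA\coloneqq\bigcup_m\CA_m$ is a $*$-algebra over $\KK$ contained in $E$.

For $r\in\QQ_{>0}$, the formula $\beta_r(f\lambda_a)\coloneqq f(\,\cdot\,/r)\lambda_{ra}$ defines an automorphism of $\CN$ with $\tau\circ\beta_r=r\tau$. Let $\Delta$ be the group of isometries of $E$ generated by:
\begin{itemize}
 \item $-\id$ and the maps $r^{-1/p}\beta_r$ with $r\in\QQ_{>0}$;
 \item left and right multiplication by the unitaries $u+(1-P_m)$, where $m\geq1$ and $u\in\CA_m$ is an orthogonal matrix.
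\end{itemize}
This group is countable and preserves $\CA$. Finally, let $\eta\coloneqq\one_{[0,1)}\in\CA$.

\begin{lem}\label{lem:nc admissible}
The set $\CC$ contains every $\KK$-multiple of a partial isometry in $\CA$, and $\CC+\CC=\CA$. In particular, $(E,\Delta,\eta)$ is admissible.
\end{lem}
\begin{proof}
Let $v\in\CA$ be a non-zero partial isometry and $r\coloneqq\tau(v^*v)\in\QQ_{>0}$. Choose $m\geq r$ with $v\in\CA_m$. Then $v$ and $\one_{[0,r)}$ are partial isometries in $\CA_m$ of the same rank $rm$. Since $\KK$ is real closed, they differ by left and right multiplication by orthogonal matrices in $\CA_m$. Moreover, $\one_{[0,r)}=r^{1/p}\cdot r^{-1/p}\beta_r(\eta)$ lies in $\CC$. This proves the first claim.

Clearly $\CC+\CC\subseteq\CA$. Conversely, let $a\in\CA_m$, and let $k$ be an integer larger than its operator norm. As $\KK$ is real closed, $b\coloneqq(k^2P_m-a^*a)^{1/2}$ belongs to $\CA_m$. Put
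\[
 a_\pm\coloneqq\tfrac12(a\pm\lambda_{2m}b)\in\CA.
\]
The ranges of $a$ and $\lambda_{2m}b$ are orthogonal, so $a_\pm^*a_\pm=\frac{k^2}{4}P_m$. Hence $a_\pm\in\CC$ by the first claim, and $a=a_++a_-$.
\end{proof}

It remains to find a substitute for Theorem~\ref{thm:MN}. In the next lemma, $D$ and $D'$ are independent, uniformly random diagonal $n\times n$ matrices with diagonal entries $\pm1$. The random vectors $x,y\in\ZZ^n$ have $2n$ independent coordinates, each of which equals $-1$, $0$, $1$ with probabilities $\frac14$, $\frac12$, $\frac14$.

\begin{lem}\label{lem:poincare}
There is an absolute constant $C_0$ with the following property. Let the additive group $\ZZ^{n\times n}$ act by affine isometries on a Hilbert space, let $o$ be a point of this space, and set $\psi(z)\coloneqq\norm{z\cdot o-o}$. Then every $n\times n$ matrix $H$ with entries $\pm1$ satisfies
\[
 \EE\,\psi(DHD')^2\leq C_0\,\EE\,\psi(xy^{\mathsf T})^2.
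\]
\end{lem}
\begin{proof}
By the theorems of Schoenberg and Bochner, for every $s>0$ the function $1-\exp(-s\psi^2)$ is an average of functions $z\mapsto1-\cos\langle\theta,z\rangle$ with $\theta\in[-\pi,\pi]^{n\times n}$. Dividing by $s$ and letting $s\to0$, we see that it suffices to prove the inequality with one of these functions in place of $\psi^2$.

Fix $\theta\neq0$. For $I,J\subseteq\{1,\dots,n\}$, let
\[
 \sigma(I,J)\coloneqq\sum_{i\in I,\,j\in J}\sin^2(\theta_{ij}/2),
\]
and let $\bar\sigma$ be the sum over all entries. The entries of $DHD'$ are orthonormal random variables, and $\theta_{ij}^2\leq\pi^2\sin^2(\theta_{ij}/2)$. Hence
\begin{equation}\label{eq:upper}
 \EE\bigl(1-\cos\langle\theta,DHD'\rangle\bigr)\leq\min\Bigl\{2,\tfrac12\sum_{i,j}\theta_{ij}^2\Bigr\}\leq5\min\{1,\bar\sigma\}.
\end{equation}

We now bound the other side from below. Each coordinate of $x$ and $y$ has characteristic function $s\mapsto\cos^2(s/2)$. Integrating over $x$ gives
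\[
 \Theta(I,J)\coloneqq\EE\cos\Bigl(\sum_{i\in I,\,j\in J}\theta_{ij}x_iy_j\Bigr)
 =\EE\prod_{i\in I}\cos^2\Bigl(\tfrac12\sum_{j\in J}\theta_{ij}y_j\Bigr).
\]
Thus $\Theta(I,J)$ does not increase when $I$ is enlarged. By symmetry, the same holds for $J$.

Choose $I$ and $J$ such that $\sigma\coloneqq\sigma(I,J)$ satisfies $\min\{1,\bar\sigma\}\leq\sigma\leq2$. If $\bar\sigma\leq2$, take all rows and columns. Otherwise, if a single row contributes more than $1$, take this row and add columns until the sum exceeds $1$. In the remaining case, take all columns and add rows until the sum exceeds $1$. Consider the random variable
\[
 Z\coloneqq\sum_{i\in I}\sin^2\Bigl(\tfrac12\sum_{j\in J}\theta_{ij}y_j\Bigr),
\]
and write $\sigma_i\coloneqq\sigma(\{i\},J)\leq2$ for $i\in I$. We have
\[
 \EE Z=\frac12\sum_{i\in I}\Bigl(1-\prod_{j\in J}\cos^2(\theta_{ij}/2)\Bigr)\geq\frac12\sum_{i\in I}(1-\exp(-\sigma_i))\geq\frac\sigma6.
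\]
Expanding the fourth power gives $\EE(\sum_{j\in J}\theta_{ij}y_j)^4\leq(\sum_{j\in J}\theta_{ij}^2)^2$. By the triangle inequality in $L^2$, it follows that
\[
 (\EE Z^2)^{1/2}\leq\frac14\sum_{i\in I,\,j\in J}\theta_{ij}^2\leq3\sigma.
\]
By the Paley--Zygmund inequality, $Z\geq\sigma/12$ with probability at least $36^{-2}$. Therefore
\[
 \EE\bigl(1-\cos\langle\theta,xy^{\mathsf T}\rangle\bigr)\geq1-\Theta(I,J)\geq\EE(1-\exp(-Z))\geq\frac{\min\{1,\bar\sigma\}}{24\cdot36^2}.
\]
Together with \eqref{eq:upper}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA:noncommutative}]
Let $G$ be the group that Theorem~\ref{thmA:general} associates with the triple of Lemma~\ref{lem:nc admissible}. It acts on $L^p(\mathcal M)$ with unbounded orbits. Suppose that $G$ does not have property (T). By the Delorme--Guichardet theorem, it then acts by affine isometries on a Hilbert space without fixed point. Let $o$, $C$ and $\omega$ be as in Theorem~\ref{thmA:general}.

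Let $n$ be a power of $2$, and let $H$ be a Hadamard matrix of size $n$. That is, $H$ has entries $\pm1$ and $H/\sqrt n$ is orthogonal. Consider the homomorphism
\[
 \ZZ^{n\times n}\to\CS,\qquad z\mapsto f_z\coloneqq\one_{[0,1)}\cdot\frac1n\sum_{i,j=1}^nz_{ij}e^1_{ij}.
\]
The norm of $f_z$ is $\frac1n$ times the Schatten $p$-norm of $z$.

The matrices $xy^{\mathsf T}$ and $DHD'$ are $\KK$-multiples of partial isometries with entries in $\KK$. By Lemma~\ref{lem:nc admissible}, their images are pure. Their norms satisfy
\[
 \norm{f_{xy^{\mathsf T}}}=\frac{\norm{x}_2\norm{y}_2}{n}\leq1,\qquad
 \norm{f_{DHD'}}=\frac{n^{1/2}\,n^{1/p}}{n}=n^{\frac1p-\frac12}.
\]
Lemma~\ref{lem:poincare} now gives
\[
 \omega\bigl(n^{\frac1p-\frac12}\bigr)^2\leq4C_0C^2
\]
for every power $n$ of $2$. Since $p<2$, this contradicts the unboundedness of $\omega$.
\end{proof}

\end{document}
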